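\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[hmargin=2.5cm,vmargin=3cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Rem}[Def]{Remark}
\theoremstyle{plain}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\cinfty}{\mathscr{C}^\infty}
\newcommand{\del}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\title[]{Global hypoellipticity and solvability of infinitely degenerate sums of squares on compact manifolds}
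\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study sums of squares of smooth real vector fields on a compact manifold, assuming neither symmetries nor a bracket condition. If the fields connect any two points, the operator is globally hypoelliptic without loss of derivatives as soon as a differential inequality on its characteristic set has positive homogeneous solutions of every negative degree. When the set where H\"ormander's condition fails is foliated, this condition is also necessary, even for hypoellipticity with a finite loss. On compact surfaces we determine all the globally hypoelliptic sums of squares, and prove that connectivity alone implies global solvability. A four-dimensional example shows that the foliation hypothesis cannot be dropped, and that global hypoellipticity does not imply exact regularity.
\end{abstract}

\maketitle

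\section{Introduction}

The subject of this paper is the global regularity and solvability of
\begin{equation}\label{eq:P}
P=\sum_{j=1}^N X_j^*X_j ,
\end{equation}
where $X_1,\dots,X_N$ are arbitrary smooth real vector fields on a compact connected manifold $M$ without boundary, and adjoints refer to a smooth positive density. H\"ormander's bracket condition~\cite{hor} is sufficient for both properties but far from necessary. Sharper results are available in the presence of a compact group of symmetries: for operators of tube type on tori~\cite{hp}, on products $T\times G$ with a compact Lie group in the work of Ara\'ujo, Ferra and Ragognette~\cite{afr1,afr2}, and for horizontal Laplacians~\cite{ok,cl}.

Without symmetries, the natural substitute for the bracket condition is \emph{transitivity}: any two points can be joined by following the flows of the $X_j$. After the example of Fujiwara and Omori~\cite{fo}, global hypoellipticity was derived from hypotheses of this kind, together with additional ones, by Amano~\cite{am} and by Omori and Kobayashi~\cite{ok}. Christ~\cite{ch} showed that transitivity alone is not enough, even on a surface. He also pointed out that no generically elliptic, transitive operator with closed range in $L^2$ was known to him that is globally hypoelliptic without being \emph{exactly regular}, that is, without preserving every Sobolev class. To our knowledge no necessary and sufficient condition has been found for general operators~\eqref{eq:P}, even in dimension two.

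We give such a condition. Let $\LL$ be the operator on $T^*M$ obtained from $-P$ by replacing each vector field with its Hamiltonian lift, and let $\Sigma$ be the characteristic set of $P$. Consider the property
\begin{equation}\label{eq:C}\tag{C}
\text{for every $s>0$ there is a smooth $F>0$ on $T^*M\setminus0$, homogeneous of degree $-s$, with $\LL F<F$ on $\Sigma$.}
\end{equation}
Our main result, Theorem~\ref{thm:main}, concerns $P$ when the fields are transitive, and $P+1$ in all cases. It says that~\eqref{eq:C} implies exact regularity. Conversely, suppose that the set where the bracket condition fails is foliated in the sense of~\eqref{eq:F} below; the set itself may be arbitrarily rough. If~\eqref{eq:C} fails, then the operator loses a fixed \emph{proportion} of the derivatives of its data. So~\eqref{eq:C}, exact regularity and global hypoellipticity with finite loss are equivalent.

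On surfaces no side conditions are needed. Theorem~\ref{thm:surf} states that $P$ is globally hypoelliptic in exactly two cases:
\begin{itemize}
\item the fields span a linear foliation of $\TT^2$ with irrational, non-Liouville slope; or
\item they are transitive, and no $X_j\wedge X_k$ has a simple zero along an arc tangent to all of them.
\end{itemize}
Thus the phenomenon found by Christ is the only obstruction for transitive fields, and among them global hypoellipticity and exact regularity coincide. We also prove that every transitive sum of squares on a surface is globally solvable.

In higher dimension the foliation hypothesis cannot be removed. Theorem~\ref{thm:exa} provides an operator in the class considered by Christ that is globally hypoelliptic, with arbitrarily small loss, but not exactly regular. We do not know whether, in dimension three or more, \eqref{eq:C} follows from~\eqref{eq:F} and global hypoellipticity with no control on the loss.

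Several ideas come from earlier work. Condition~\eqref{eq:C} is inspired by the sufficient conditions for regularity of the $\bar\del$-Neumann problem due to Boas and Straube~\cite{bs} and Kohn~\cite{ko}. Homogeneous Lyapunov functions for linearized stochastic flows are classical~\cite{bax}, and DeWitt and Dolgopyat~\cite{dd} use homogeneous symbols to estimate random transfer operators. In Section~\ref{sec:surf} we follow Christ's plan of confronting \emph{a priori} estimates with the failure of exact regularity, and we use his one-dimensional model. Our example relies on the Aharonov--Bohm effect, as in the work of Christ and Fu~\cite{cf}. The main new tool is Proposition~\ref{prop:loss}, in which an average over frequencies rules out cancellation between the paths of the diffusion generated by $-P$.

Section~\ref{sec:prel} collects facts about that diffusion. Section~\ref{sec:gen} contains the general results, which are combined in Section~\ref{sec:char}. Surfaces are treated in Section~\ref{sec:surf} and the example in Section~\ref{sec:exa}. In Section~\ref{sec:prop} we deduce a theorem on propagation of regularity that extends the one in~\cite{afr1}.

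\section{Preliminaries}\label{sec:prel}

Let $n=\dim M$. We fix a Riemannian metric whose volume is the given density, normalized to have mass one. We write $\bar f=\int f$, and $\|f\|_s=\|(1+\Delta)^{s/2}f\|_{L^2}$ for the norm of $H^s$. With $X_0=\sum_j(\dv X_j)X_j$ we have $-P=\sum_{j\ge1}X_j^2+X_0$. For $0\le j\le N$ let $H_j$ be the Hamiltonian field of the function $\zeta\mapsto\zeta(X_j)$ on $T^*M$. Its flow lifts that of $X_j$, and $H_j\,\zeta(Y)=\zeta([X_j,Y])$. Set
\[
\LL=\sum_{j=1}^NH_j^2+H_0,\qquad \Sigma=\{\zeta\in T^*M\setminus0:\ \zeta(X_1)=\dots=\zeta(X_N)=0\}.
\]
Let $\mathfrak g(x)\subset T_xM$ be the space of values at $x$ of the Lie algebra generated by $X_1,\dots,X_N$, and let $Z$ be the compact set where $\mathfrak g(x)\ne T_xM$. A \emph{symbol} is a smooth, real, positively homogeneous function on $T^*M\setminus0$.

The \emph{orbits} of the system are those of the group generated by the flows of $X_1,\dots,X_N$. By Sussmann's theorem~\cite{su} they are immersed submanifolds, with tangent space at $x$ spanned by the vectors $(Dg)^{-1}X_j(g(x))$, $g$ in that group. Transitivity means that there is only one orbit. \emph{Throughout the paper, $Q=P+\kappa$, where either $\kappa=1$, or $\kappa=0$ and the system is transitive.}

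\begin{Def}
In the following, $u$ ranges over $\D'(M)$. We say that $Q$:
\begin{enumerate}
\item is \emph{globally hypoelliptic} if $Qu\in\cinfty$ implies $u\in\cinfty$;
\item has \emph{loss $m$} if $Qu\in H^{s+m}$ implies $u\in H^s$ for every $s\in\R$, and is \emph{exactly regular} if it has loss $0$;
\item has \emph{sublinear loss} if for each $\epsilon>0$ there are arbitrarily large $s$ for which $Qu\in H^{(1+\epsilon)s}$ implies $u\in H^s$;
\item is \emph{globally solvable} if $Q:\cinfty\to\cinfty$ has closed range (see~\cite[Proposition~3.3]{afr1}).
\end{enumerate}
The same terms are used for $P$ when the system is not transitive.
\end{Def}

\subsection{The diffusion and its lift}

Consider the Stratonovich equation
\[
dx_t=\sqrt2\sum_{j=1}^NX_j(x_t)\circ dW^j_t+X_0(x_t)\,dt .
\]
Its solutions form a flow of diffeomorphisms $\phi_t$ with independent stationary increments, depending smoothly on any parameters in the equation. The $\mathscr C^k$ norms of $\phi_t^{\pm1}$ have moments of all orders, which grow at most exponentially in $t$; see~\cite[Chapter~4]{ku}. The semigroup $S_tf=\EE[f\circ\phi_t]$ preserves $\cinfty$ and satisfies $\del_tS_tf=-PS_tf=-S_tPf$. It is therefore symmetric, and a contraction on $L^2$ and on $L^\infty$.

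For $\zeta\in T_x^*M\setminus0$, the covector $\zeta_t=\zeta\circ(D\phi_t)^{-1}$ at $x_t=\phi_t(x)$ solves the same equation with $H_j$ in place of $X_j$. If $b$ is a symbol, then $b_t(\zeta)=\EE[b(\zeta_t)]$ is a symbol of the same degree and $\del_tb_t=\LL b_t$. We shall use the support theorem~\cite{sv}: the support of the law of either process is the closure of the set of trajectories obtained by replacing $W$ with a piecewise smooth path.

Let $\Omega_t$ be the event that $\zeta_r\in\Sigma$ for all $r\in[0,t]$, and put
\[
m_s(t)=\sup_{|\zeta|=1}\EE\big[|\zeta_t|^{-s};\Omega_t\big],\qquad s\ge0 .
\]
By the Markov property $m_s$ is submultiplicative. With $V(\zeta)=\sum_{j\ge1}\zeta(X_j)^2/|\zeta|^2$, we have
\begin{equation}\label{eq:kill}
\exp\Big(-R\int_0^tV(\zeta_r)\,dr\Big)\downarrow 1_{\Omega_t}\qquad\text{as }R\to\infty\quad(t>0).
\end{equation}

\begin{Lem}\label{lem:ito}
Let $f\in\cinfty(T^*M\setminus0)$. Almost surely, the following holds on every nondegenerate time interval.
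\begin{enumerate}
\item If $f(\zeta_r)$ is constant, then $H_jf(\zeta_r)=0$ for $1\le j\le N$.
\item If $H_jf(\zeta_r)=0$ for $0\le j\le N$, then $f(\zeta_r)$ is constant.
\end{enumerate}
In particular, on $\Omega_t$ with $t>0$, the covector $\zeta_r$ annihilates $\mathfrak g(x_r)$ and $x_r\in Z$ for all $r\le t$.
\end{Lem}

\begin{proof}
By It\^o's formula $df(\zeta_r)=\sqrt2\sum H_jf\,dW^j+\LL f\,dr$. The quadratic variation is $2\sum(H_jf)^2dr$, which gives (1). In case (2), applying (1) to $H_jf$ shows that $\LL f$ vanishes as well, so all the integrands vanish. For the last assertion apply (1) repeatedly to the functions $\zeta(Y)$, with $Y$ an iterated bracket.
\end{proof}

The next lemma is proved by a classical argument of Malliavin calculus; compare~\cite{bl}.

\begin{Lem}\label{lem:doeblin}
If the system is transitive, there are $C,c>0$ such that $m_0(t)\le Ce^{-ct}$ and $\|S_tf-\bar f\|_{L^\infty}\le Ce^{-ct}\|f\|_{L^\infty}$.
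\end{Lem}

\begin{proof}
By Sussmann's theorem, any $\zeta\in\Sigma$ is moved out of $\Sigma$ by some composition of flows of $H_1,\dots,H_N$. Fast controls make the drift negligible, so the support theorem gives $\PP(\Omega_1)<1$. This probability is upper semicontinuous in $\zeta$ by~\eqref{eq:kill}. Hence $m_0(1)<1$, which proves the first bound.

Fix $x_0\in M$. The covectors $\zeta\in T^*_{x_0}M$ with $\zeta_r(X_j)=0$ for all $r\le t$ and all $j$ form a random subspace that decreases with $t$. While it is nonzero, its dimension drops in each unit of time with conditional probability at least $1-m_0(1)$. So it is zero at time $n$ with positive probability. If $W$ is shifted by $\theta h$, with $h$ a smooth path, the derivative of $\phi_n(x_0)$ at $\theta=0$ is
\[
\sqrt2\sum_j\int_0^nD\phi_n(D\phi_r)^{-1}X_j(x_r)\,\dot h^j(r)\,dr .
\]
On the event above these vectors span $T_{x_n}M$, as $h$ runs over a countable dense family. Thus there are $h_1,\dots,h_n$ such that, with positive probability, the map $\theta\mapsto\phi_n^{W+\sum\theta_ih_i}(x_0)$ has invertible differential at $0\in\R^n$.

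By the inverse function theorem and countable exhaustion, there are an event $\Omega'$ of positive probability, a neighborhood $U$ of $x_0$, a ball $B$ and $c'>0$ with the following properties. On $\Omega'$, for every $x\in U$, the image of Lebesgue measure on $\{|\theta|\le1\}$ under $\theta\mapsto\phi_n^{W+\sum\theta_ih_i}(x)$ dominates $c'\,\mathrm{vol}|_B$. Moreover, the Cameron--Martin densities of these shifts are at least $c'$ on $\Omega'$. Averaging the Cameron--Martin formula over $\theta$, we see that the law of $\phi_n(x)$ dominates a fixed positive multiple of $\mathrm{vol}|_B$ for all $x\in U$.

Finally, $\PP(\phi_1(x)\in U)$ is lower semicontinuous in $x$, and positive by transitivity and the support theorem. So Doeblin's condition holds at time $n+1$, and the oscillation of $S_tf$ decays exponentially. Its mean is $\bar f$.
\end{proof}

Put $R_tf=e^{-\kappa t}S_t(f-\bar f)$. By Lemma~\ref{lem:doeblin} (or trivially if $\kappa=1$), symmetry and interpolation,
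\begin{equation}\label{eq:decay}
\|R_t\|_{L^\infty\to L^\infty}+\|R_t\|_{L^2\to L^2}\le Ce^{-ct}.
\end{equation}
The Green operator $\GG=\int_0^\infty R_t\,dt$ is thus bounded on $L^2$ and on $L^\infty$. It satisfies $Q\GG f=f-\bar f$ for $f\in L^2$, and $\GG Qf=f-\bar f$ for $f\in\cinfty$.

\subsection{A commutator identity}

All pseudodifferential operators below are classical.

\begin{Lem}\label{lem:comm}
Let $b$ be a symbol of degree $2\sigma$. Let $B,B'$ be symmetric operators with principal symbols $b$ and $\LL b$. Then for $u\in\cinfty$
\[
2\re\langle Pu,Bu\rangle=2\sum_j\langle BX_ju,X_ju\rangle-\langle B'u,u\rangle+O\Big(\big(\|u\|_\sigma+\textstyle\sum_j\|X_ju\|_\sigma\big)\|u\|_{\sigma-1}\Big).
\]
\end{Lem}

\begin{proof}
The left side equals $2\sum\langle BX_ju,X_ju\rangle+2\sum\re\langle X_ju,[X_j,B]u\rangle$. Up to an admissible error we may replace $[X_j,B]$ by a symmetric operator $C_j$ with the same principal symbol $H_jb$. Then
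\[
2\re\langle X_ju,C_ju\rangle=-\big\langle([X_j,C_j]+(\dv X_j)C_j)u,u\big\rangle .
\]
The sum of the operators on the right has principal symbol $\sum(H_j^2b+(\dv X_j)H_jb)$. This differs from $\LL b$ by $\sum\zeta(X_j)r_j$, with $r_j$ of degree $2\sigma-1$, which again produces an admissible error.
\end{proof}

\section{Global regularity: general results}\label{sec:gen}

We first relate~\eqref{eq:C} to the diffusion.

\begin{Lem}\label{lem:lyap}
If $m_s(t)<e^t$ for some $t>0$, there is a positive symbol $F$ of degree $-s$ with $\LL F<F$ on $\Sigma$.
\end{Lem}

\begin{proof}
Let $F_r(\zeta)=\EE\big[|\zeta_r|^{-s}\exp(-r-R\int_0^rV(\zeta_{r'})dr')\big]$. This is a positive symbol of degree $-s$, and $\del_rF_r=(\LL-1-RV)F_r$. By~\eqref{eq:kill} and compactness, $F_t<F_0$ when $R$ is large. Then $F=\int_0^tF_r\,dr$ satisfies $(\LL-1-RV)F=F_t-F_0<0$, and $V=0$ on $\Sigma$.
\end{proof}

\begin{Prop}\label{prop:suff}
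If~\eqref{eq:C} holds, then $\GG$ is bounded on every $H^s$ and $Q$ is exactly regular.
\end{Prop}

\begin{proof}
Fix $\sigma>0$ and take $F$ of degree $-2\sigma$ as in~\eqref{eq:C}. For large $R$ the symbol $F-\LL F+RV|\zeta|^{-2\sigma}$ is positive everywhere. Let $B$ be a positive invertible operator with principal symbol $F$, and let $B'$ be as in Lemma~\ref{lem:comm}. G\aa rding's inequality gives
\[
\langle Bw,w\rangle-\langle B'w,w\rangle+R\sum\|X_jw\|^2_{-\sigma-1}\ge c\|w\|_{-\sigma}^2-C\|w\|^2_{-\sigma-1}.
\]
Also $\langle BX_jw,X_jw\rangle\ge c\|X_jw\|^2_{-\sigma}$, and $\|X_jw\|^2_{-\sigma-1}\le\epsilon\|X_jw\|^2_{-\sigma}+C_\epsilon\|w\|^2_{-\sigma-1}$. Absorbing the errors in Lemma~\ref{lem:comm}, we obtain
\[
2\re\langle Pw,Bw\rangle\ge-\langle Bw,w\rangle-C\|w\|_{-\sigma-1}^2 .
\]
Now take $w=B^{-1}u$. Since $P$ is symmetric and $\langle B^{-1}u,u\rangle\asymp\|u\|_\sigma^2$,
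\[
2\re\langle Pu,B^{-1}u\rangle\ge-\langle B^{-1}u,u\rangle-C\|u\|^2_{\sigma-1}\ge-2\langle B^{-1}u,u\rangle-C'\|u\|_0^2 .
\]
Gronwall's lemma yields $\|S_t\|_{H^\sigma\to H^\sigma}\le C_\sigma e^t$, with a rate independent of $\sigma$. Interpolating with~\eqref{eq:decay}, the norm of $R_t$ on $H^{\theta\sigma}$ is $O(e^{(\theta-(1-\theta)c)t})$, which decays for a small fixed $\theta$. As $\sigma$ is arbitrary, $\GG$ is bounded on $H^s$ for all $s\ge0$, and for $s<0$ by duality. The identity $\GG Qu=u-\bar u$ then extends to $\D'(M)$, and exact regularity follows.
\end{proof}

In the opposite direction we have the following obstruction, which needs no geometric hypothesis.

\begin{Prop}\label{prop:loss}
Let $\chi,C_0>0$ and let $\mathcal B$ be a bounded subset of $\cinfty(M;\R)$. Suppose that for arbitrarily large $T$ there are $x\in M$ and $\varphi\in\mathcal B$ with
\begin{equation}\label{eq:conc}
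\int_0^T\PP\Big(\varphi(\phi_t(x))=0,\ |d(\varphi\circ\phi_t)(x)|\ge e^{\chi T}\Big)\,dt\ge e^{-C_0T}.
\end{equation}
Then there is $\epsilon>0$ such that $\GG$ is not bounded from $H^{(1+\epsilon)s}$ to $H^s$ for any large $s$.
\end{Prop}

\begin{proof}
Let $C_1=C_0+1$, and choose $C_2>0$ with $\EE\|\varphi\circ\phi_t\|_{\mathscr C^2}\le Ce^{C_2t}$ for $\varphi\in\mathcal B$. With $c$ as in~\eqref{eq:decay}, fix $K_1\ge1$ and $K_2$ such that $cK_1>C_1$ and $K_2/2>C_1+C_2K_1$. Suppose that
\begin{equation}\label{eq:assume}
\|\GG f\|_{\mathscr C^{2\ell}}\le C\|f\|_{\mathscr C^{2\ell+m}},\qquad f\in\cinfty,
\end{equation}
for some integers $\ell\ge1$, $m\ge0$. We shall show that $K_2m\ge2\ell\chi-C_1$. By Sobolev embedding this proves the proposition, for any $\epsilon<\chi/K_2$.

Take $T,x,\varphi$ as in~\eqref{eq:conc}. For one vector $e$ of an orthonormal basis of $T_xM$, the derivative $\beta_t=d(\varphi\circ\phi_t)(x)e$ satisfies
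\begin{equation}\label{eq:beta}
\int_0^T\PP\big(\varphi(x_t)=0,\ |\beta_t|\ge n^{-1/2}e^{\chi T}\big)\,dt\ge n^{-1}e^{-C_0T}.
\end{equation}
Consider the finite difference
\[
\mathcal D_hu=\sum_{j=-\ell}^\ell(-1)^j\binom{2\ell}{\ell+j}u(\exp_x(jhe)).
\]
For $\omega\ge1$ and $0<\delta<e^{-\chi T}$, let $f_\omega=\cos(\omega\varphi)$ and $h=\delta/\omega$. By~\eqref{eq:assume},
\begin{equation}\label{eq:upper}
|\mathcal D_h\GG f_\omega|\le C_\ell h^{2\ell}\omega^{2\ell+m}\le C_\ell e^{-2\ell\chi T}\omega^m .
\end{equation}
On the other hand, Taylor's formula gives
\[
\omega\,\varphi\circ\phi_t(\exp_x(jhe))=\omega\varphi(x_t)+j\delta\beta_t+O_\ell\big(\omega^{-1}\|\varphi\circ\phi_t\|_{\mathscr C^2}\big).
\]
The operator $\mathcal D_h$ kills constants, and $\sum_j(-1)^j\binom{2\ell}{\ell+j}\cos(a+jb)=(2\sin\frac b2)^{2\ell}\cos a$. Using~\eqref{eq:decay} for $t\ge K_1T$, we get
\begin{equation}\label{eq:main}
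\mathcal D_h\GG f_\omega=\int_0^{K_1T}e^{-\kappa t}\,\EE\Big[\big(2\sin\tfrac{\delta\beta_t}2\big)^{2\ell}\cos(\omega\varphi(x_t))\Big]dt+O_\ell\big(e^{-cK_1T}+\omega^{-1}e^{C_2K_1T}\big).
\end{equation}

Let $I(\omega)$ be the average of the integral in~\eqref{eq:main} over $\delta\in(0,e^{-\chi T})$. Then $I(\omega)=\int\cos(\omega y)\,d\pi(y)$, where $\pi$ is a \emph{positive} measure on $\R$, independent of $\omega$, of mass at most $4^\ell K_1T$. When $|\beta|\ge n^{-1/2}e^{\chi T}$, the average of $(2\sin\frac{\delta\beta}2)^{2\ell}$ is at least some $c_\ell>0$. So~\eqref{eq:beta} gives $\pi(\{0\})\ge c_\ell' e^{-C_1T}$. By positivity of the Fej\'er kernel, for every $\lambda>0$,
\[
\pi(\{0\})\le\int\Big(\frac{\sin(\lambda y/2)}{\lambda y/2}\Big)^2d\pi(y)=\frac2\lambda\int_0^\lambda\Big(1-\frac\omega\lambda\Big)I(\omega)\,d\omega .
\]
Take $\lambda=e^{K_2T}$. Bound $I(\omega)$ by the mass of $\pi$ for $\omega\le\sqrt\lambda$, and by~\eqref{eq:upper} and~\eqref{eq:main} otherwise. This yields
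\[
c_\ell' e^{-C_1T}\le C_\ell\big(e^{(K_2m-2\ell\chi)T}+e^{-cK_1T}+Te^{(C_2K_1-K_2/2)T}\big).
\]
The last two terms are $o(e^{-C_1T})$. Letting $T\to\infty$ gives $K_2m\ge2\ell\chi-C_1$.
\end{proof}

\section{A characterization of the exact regularity of $Q$}\label{sec:char}

Our geometric hypothesis is the following:
\begin{equation}\label{eq:F}\tag{F}
\parbox{0.85\textwidth}{$Z$ is contained in an embedded submanifold of $M$, possibly an open set, that carries a smooth foliation $\FF$ with $T_x\FF=\mathfrak g(x)$ for every $x\in Z$.}
\end{equation}
Nothing is required away from $Z$, nor of the shape of $Z$. The hypothesis holds, for instance, if $\mathfrak g(x)$ has constant dimension on $M$, or if it has dimension one on $Z$.

\begin{Thm}\label{thm:main}
Consider the following properties:
\begin{enumerate}
\item condition~\eqref{eq:C} holds;
\item $Q$ is exactly regular;
\item $Q$ is globally hypoelliptic with a finite loss;
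\item $Q$ has sublinear loss.
\end{enumerate}
Then $(1)\Rightarrow(2)\Rightarrow(3)\Rightarrow(4)$, and under~\eqref{eq:F} all four are equivalent.
\end{Thm}

The first implication is Proposition~\ref{prop:suff}, and the next two are trivial. By the closed graph theorem, (4) implies that for each $\epsilon>0$ the operator $\GG$ is bounded from $H^{(1+\epsilon)s}$ to $H^s$ for arbitrarily large $s$. So it remains to prove the next proposition.

\subsection*{Necessity of~\eqref{eq:C}}

\begin{Prop}\label{prop:nec}
If~\eqref{eq:F} holds and~\eqref{eq:C} fails, then the conclusion of Proposition~\ref{prop:loss} holds.
\end{Prop}

\begin{proof}
By Lemma~\ref{lem:lyap} there is $s>0$ with $m_s(T)\ge e^T$ for all $T$. Given a large $T$, choose a unit covector $\zeta$, over a point $x$, with $\EE[|\zeta_T|^{-s};\Omega_T]\ge e^T/2$. By the Markov property, $\EE[|\zeta_t|^{-s};\Omega_t]\ge ce^T$ for all $t\in[T-1,T]$. The event $|\zeta_t|>e^{-T/2s}$ contributes at most $e^{T/2}$ to this expectation, and $\EE|\zeta_t|^{-2s}$ grows at most exponentially. The Cauchy--Schwarz inequality therefore gives $C_3$, independent of $T$, such that
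\begin{equation}\label{eq:prob}
\PP\big(\Omega_t,\ |\zeta_t|\le e^{-T/2s}\big)\ge e^{-C_3T},\qquad T-1\le t\le T .
\end{equation}

Cover $Z$ by finitely many charts, say $d$, of a regular foliated atlas of $\FF$~\cite[Section~1.2]{cc}. A plaque of one chart meets at most one plaque of any other. For each chart choose finitely many functions $z_i\in\cinfty(M;\R)$, including extensions of the transverse coordinates, that are constant on its plaques and whose differentials span the conormal spaces of the plaques, uniformly in the chart.

On $\Omega_t$ the path $x_r$ stays in $Z$, where $X_jz_i=0$ by~\eqref{eq:F}. By Lemma~\ref{lem:ito}, it stays in a single plaque as long as it stays in a chart. Let $\delta$ be such that every closed $\delta$-ball in $Z$ lies in one of the charts, and let $\tau_1<\tau_2<\cdots$ be the successive times at which the path has moved a distance $\delta$. For large $\beta$ we have $\EE e^{-\beta\tau_1}\le e^{-1}$, uniformly in the starting point. Hence $\PP(\tau_k\le T)\le e^{\beta T-k}$, which is less than $\frac12e^{-C_3T}$ for some $k=O(T)$. On $\Omega_t\cap\{\tau_k>T\}$, the point $x_t$ belongs to one of at most $d^{k+1}$ plaques, and this list depends only on $x$ and $k$.

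So there is a single plaque $B$ such that~\eqref{eq:prob}, integrated over $t\in[T-1,T]$, remains true with the extra requirement $x_t\in B$ and a larger $C_3$. On this event $\zeta_t$ annihilates $\mathfrak g(x_t)=T_{x_t}B$. Thus $\zeta_t=\sum\eta_i\,dz_i$ with $|\eta_i|\le Ce^{-T/2s}$. Since
\[
\zeta=\zeta_t\circ D\phi_t=\sum_i\eta_i\,d(z_i\circ\phi_t)(x)
\]
is a unit covector, $|d(z_i\circ\phi_t)(x)|\ge e^{T/4s}$ for some $i$, once $T$ is large. Hence~\eqref{eq:conc} holds with $\chi=1/(4s)$ for one of the functions $\varphi=z_i-z_i|_B$. These functions range over a bounded subset of $\cinfty$.
\end{proof}

\section{Global hypoellipticity and solvability on surfaces}\label{sec:surf}

In this section $n=2$.

\begin{Def}
A \emph{worm point} is a point of an open smooth arc, tangent to all of $X_1,\dots,X_N$, at which some $X_j\wedge X_k$ has nonzero derivative. (Every $X_j\wedge X_k$ vanishes along such an arc.)
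\end{Def}

\begin{Thm}\label{thm:surf}
Let $M$ be a compact connected surface.
\begin{enumerate}
\item If the system is transitive, then $Q$ is globally solvable. Moreover, the following are equivalent: $Q$ is globally hypoelliptic; $Q$ is exactly regular; there is no worm point.
\item If the system is not transitive, then $P$ is globally hypoelliptic if and only if there is a diffeomorphism $M\cong\TT^2$ under which $X_j=a_j(\del_x+\alpha\del_y)$, where $\sum a_j^2>0$ and $\alpha$ is irrational and not a Liouville number.
\end{enumerate}
\end{Thm}

For example, $-\del_x^2-\del_ya(x,y)^2\del_y$ is globally hypoelliptic on $\TT^2$ if and only if $a$ vanishes identically on no horizontal circle, and there is no horizontal segment on which $a=0$ and $\del_ya\ne0$.

\subsection{Characteristic arcs}

Assume that the system is transitive, so that the $X_j$ have no common zero. Let $D$ be the compact set where they span only a line. Near $D$ the tensor $\sum X_j\otimes X_j$ has two distinct eigenvalues. Let $\FF$ be the foliation tangent to the eigenline of the larger one. Then $X_j\in T\FF$ on $D\supset Z$, so~\eqref{eq:F} holds.

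A \emph{characteristic arc} is a maximal nondegenerate segment of a leaf of $\FF$ contained in $D$. These arcs are compact and of uniformly bounded length. Otherwise $D$ would contain a complete leaf, and this leaf would be an orbit.

Near any point of $D$, or any characteristic arc $J$, there are coordinates $(x,y)$ with $\del_x$ tangent and $\del_y$ orthogonal to $\FF$. We arrange that $J=[0,L]\times\{0\}$. Write $X_j=a_j\del_x+c_j\del_y$, and let $\rho\,dx\,dy$ be the density. Then $\sum a_jc_j=0$, so
\[
\rho P=-\del_x\,\rho\Big(\sum a_j^2\Big)\del_x-\del_y\,\rho\Big(\sum c_j^2\Big)\del_y,\qquad \sum a_j^2>0 .
\]
For $0\le x\le L$ we have $c_j=y\tilde c_j$ with $\tilde c_j$ smooth. Put
\[
\rho_0(x)=\rho(x,0),\qquad p(x)=\rho_0\sum a_j(x,0)^2,\qquad q(x)=\rho_0\sum\tilde c_j(x,0)^2 .
\]
Since $\sum_{j<k}(a_jc_k-a_kc_j)^2=\sum a_j^2\sum c_j^2$, the worm points of $J$ are the interior points where $q>0$. Near a worm point $D$ coincides with $J$, so only countably many arcs contain worm points.

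Let $(\xi,\eta)$ be dual to $(x,y)$. The fields $H_j$ are tangent to the conormal bundle $\{y=\xi=0\}$ of $J$, and there
\begin{equation}\label{eq:Hj}
H_j=a_j\del_x-\tilde c_j\,\eta\del_\eta,\qquad H_0=\sum(\dv X_j)H_j,\qquad \dv X_j=\rho_0^{-1}\del_x(\rho_0a_j)+\tilde c_j .
\end{equation}

\begin{Lem}\label{lem:flat}
There is a constant $C$ with the following property. Almost surely, if $\Omega_t$ holds and $x_r$ is not a worm point for any dyadic $r\in(0,t)$, then $C^{-1}\le|\zeta_t|/|\zeta|\le C$.
\end{Lem}

\begin{proof}
On $\Omega_t$ the path $x_r$ lies in $D$. By Lemma~\ref{lem:ito}, the coordinate $y$ is locally constant along it and $x$ is not. So its range is a nondegenerate segment of a characteristic arc. Worm points form an open subset of the arc, hence $q=0$ on this segment. By~\eqref{eq:Hj} and Lemma~\ref{lem:ito}, $\eta$ is constant along the path. Thus $\zeta_t$ is the image of $\zeta$ under the linear holonomy of $\FF$ along a segment in $D$ of bounded length.
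\end{proof}

\begin{Lem}\label{lem:worm}
Condition~\eqref{eq:C} holds if and only if there is no worm point.
\end{Lem}

\begin{proof}
If there is none, each $m_s$ is bounded by Lemma~\ref{lem:flat}, and Lemma~\ref{lem:lyap} applies. Conversely, let $F$ be as in~\eqref{eq:C}, and write $F=\eta^{-s}f(x)$ on the half $\eta>0$ of the conormal bundle of $J$. By~\eqref{eq:Hj} and $\sum a_j\tilde c_j=0$, the inequality $\LL F<F$ reads
\[
(pf')'+s(s+1)qf<\rho_0f .
\]
Multiply by $\psi^2/f$, with $\psi\in\mathscr C_c^\infty(0,L)$, and integrate by parts. We get $s(s+1)\int q\psi^2\le\int(p\psi'^2+\rho_0\psi^2)$. As $s$ is arbitrary, $q=0$.
\end{proof}

\subsection{A priori estimates}

For each arc containing a worm point, consider the eigenvalues $\lambda>0$ of
\begin{equation}\label{eq:SL}
-(p\varphi')'+\kappa\rho_0\varphi=\lambda q\varphi,\qquad\varphi(0)=\varphi(L)=0 .
\end{equation}
The corresponding numbers $\sqrt{\lambda+1/4}$, for all such arcs, form a countable set $S$.

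\begin{Prop}\label{prop:apriori}
If $s>0$ and $s\notin S$, then $\|u\|_s\le C_s(\|Qu\|_s+\|u\|_0)$ for all $u\in\cinfty$.
\end{Prop}

\begin{proof}
Otherwise there are real $u_k\in\cinfty$ with $\|u_k\|_s=1$ and $\|Qu_k\|_s+\|u_k\|_0\to0$. Lemma~\ref{lem:comm} with $B=(1+\Delta)^s$ shows that $X_ju_k$ is bounded in $H^s$. After passing to a subsequence, there is a defect measure~\cite{ge}. This is a probability measure $\mu$ on the unit cosphere bundle with $\langle Bu_k,u_k\rangle\to\mu(b)$ for every $B$ of order $2s$ with principal symbol $b$. It is carried by $\Sigma$, because $X_ju_k\to0$ in $H^{s-1}$.

\emph{Step 1: $\mu$ gives no mass to the covectors over worm points.} Fix an arc $J$ and an open interval $I\Subset(0,L)$ with $q>0$ on $\bar I$. Let $v_k$ be the product of $u_k$ with a cutoff that equals $1$ near $J$. We take its support so thin that $\sum\tilde c_j^2>0$ on the part where $x\in\bar I$. The fields $\del_x$ and $c_j\del_y$ are smooth combinations of the $X_i$. Hence:
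\begin{itemize}
\item $v_k$ and $\del_xv_k$ are bounded in $H^s(\R^2)\subset L^2(\R_x;H^s(\R_y))$;
\item $y\del_yv_k$ is bounded in $L^2(I;H^s(\R_y))$;
\item $Qv_k$ is the sum of a term tending to $0$ in $H^s$ and a term that is bounded in $H^s$ and vanishes in a fixed neighborhood of $J$.
\end{itemize}

Fix a real $\beta\in\mathscr C_c^\infty(I)$. Let $w_k=\int\beta v_k\,dx$, and let $g_k$ be the product of $(1-\del_y^2)^sw_k$ with a fixed cutoff equal to $1$ on the supports of all $w_k$. Then $\int w_kg_k\,dy=\|w_k\|_s^2$. Both $g_k$ and $y\del_yg_k$ are bounded in $H^{-s}(\R)$, and $g_k\to0$ weakly. By Rellich's lemma $yg_k\to0$ in $H^{-s}$. Put
\[
g_k^\theta(y)=e^{(s+1/2)\theta}g_k(e^\theta y),\qquad K_k(x,\theta)=\int v_k(x,y)\,g_k^\theta(y)\,dy .
\]
Up to a constant factor, $\|g_k^\theta\|^2_{-s}=\int(e^{-2\theta}+\eta^2)^{-s}|\hat g_k(\eta)|^2d\eta$, and $\hat g_k\to0$ locally uniformly. So $\limsup_k\|g^\theta_k\|_{-s}$ is bounded independently of $\theta$. The functions $K_k$ are locally equicontinuous. Along a subsequence they converge locally uniformly to a function $K$, and $K(\cdot,\theta)$ is bounded in $H^1(\R)$ uniformly in $\theta\in\R$.

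Near a point $(x_1,0)\notin D$ the $X_j$ span the tangent space, so $v_k\to0$ in $H^s$ there. Together with $yg_k^\theta\to0$, this gives $K(x,\theta)=0$ for $x$ near $x_1$. By maximality of $J$, such points accumulate at both ends of $J$. Hence $K(0,\theta)=K(L,\theta)=0$.

For $0<x<L$ we have
\[
\rho Q=-\del_xp\,\del_x+\kappa\rho_0-q\big((y\del_y+\tfrac12)^2-\tfrac14\big)+yR,
\]
where $R$ is a polynomial in $\del_x$ and $y\del_y$ with smooth coefficients. Test $\rho Qv_k$ against $\psi(x)G_k(y)$, where $G_k=\int\gamma(\theta)g_k^\theta\,d\theta$, $\psi\in\mathscr C_c^\infty(0,L)$ and $\gamma\in\mathscr C_c^\infty(\R)$. Note that
\[
(y\del_y+\tfrac12)g_k^\theta=(\del_\theta-s)g_k^\theta .
\]
So each $(y\del_y)^iG_k$ has the same form as $G_k$. It is therefore bounded in $H^{-s}$, and its product with $y$ tends to $0$. It follows that the pairing tends to $0$, and so does the contribution of $yR$. Since $\rho Q$ is symmetric for $dx\,dy$, we obtain in the sense of distributions
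\[
-\del_x(p\,\del_xK)+\kappa\rho_0K=q\big((\del_\theta-s)^2-\tfrac14\big)K\qquad\text{on }(0,L)\times\R .
\]

If $\varphi$ solves~\eqref{eq:SL}, then $K_\varphi(\theta)=\int q\varphi K\,dx$ is bounded on $\R$ and satisfies $(\del_\theta-s)^2K_\varphi=(\lambda+\frac14)K_\varphi$. It is a combination of the exponentials $e^{(s\pm\sqrt{\lambda+1/4})\theta}$, so it vanishes because $s\notin S$. Apply the spectral theorem to the compact form $\int q\varphi^2$ on $H^1_0(0,L)$, normed by $\int(p\varphi'^2+\kappa\rho_0\varphi^2)$. It shows that $qK=0$.

In particular $\|w_k\|_s^2=\int\beta K_k(x,0)\,dx\to0$, and this holds for the whole sequence, as the argument applies to any subsequence. Now $\beta$ is arbitrary, and the maps $x\mapsto v_k(x,\cdot)\in H^s(\R)$ are equicontinuous. Hence $\beta v_k\to0$ in $L^2(\R_x;H^s(\R_y))$. It also tends to $0$ in $H^s(\R_x;L^2(\R_y))$ by interpolation, since $\del_xv_k$ is bounded in $H^s$. So $\beta v_k\to0$ in $H^s(\R^2)$. Countably many intervals $I$ cover the worm points, and Step~1 follows.

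\emph{Step 2.} Let $b$ be a positive symbol of degree $2s$. Lemma~\ref{lem:comm} and G\aa rding's inequality give $\mu(\LL b)\ge2\kappa\mu(b)\ge0$. Applying this to $b_t=\EE[b(\zeta_t)]$, we get
\[
\mu(b)\le\int\EE[b(\zeta_t)]\,d\mu(\zeta).
\]
This is an inequality between finite measures. It therefore holds for all nonnegative Borel functions $b$ that are homogeneous of degree $2s$. By Step~1, $\mu$ is carried by the cone $\Gamma\subset\Sigma$ of covectors that do not lie over worm points. So we may iterate the inequality with time step $2^{-i}$, multiplying by $1_\Gamma$ each time. Let $i\to\infty$ and use Lemma~\ref{lem:flat}. For every integer $t\ge1$,
\[
1=\mu(|\zeta|^{2s})\le\int\EE\big[|\zeta_t|^{2s};\ \zeta_r\in\Gamma\text{ for all dyadic }r\in(0,t]\big]d\mu\le Cm_0(t).
\]
This contradicts Lemma~\ref{lem:doeblin}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:surf}}

(1) Since $\|u-\bar u\|_0\le C\|Qu\|_0$, Proposition~\ref{prop:apriori} gives $\|u-\bar u\|_s\le C_s\|Qu\|_s$ for smooth $u$ and arbitrarily large $s$. Hence $Q$ has closed range in $\cinfty$. If there is no worm point, $Q$ is exactly regular by Lemma~\ref{lem:worm} and Theorem~\ref{thm:main}, and so it is globally hypoelliptic. Suppose finally that $Q$ is globally hypoelliptic. Then $\GG$ preserves $\cinfty$, and by the estimate just obtained it is bounded on $H^s$ for arbitrarily large $s$. Proposition~\ref{prop:nec} shows that~\eqref{eq:C} holds, so there is no worm point.

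(2) Suppose that $P$ is globally hypoelliptic, and let $O$ be an orbit. The diffusion started in $O$ stays in $\bar O$. Time averages of its law accumulate at a probability measure $h$, supported in $\bar O$, with $Ph=0$. Then $h$ is smooth and $\sum\|X_jh\|_0^2=0$. The indicator function of each set $\{h>c\}$ is annihilated by the $X_j$, so it is smooth too. Therefore $h$ is constant and $O$ is dense.

As all orbits are dense, an open orbit would be the only one. Hence all orbits are curves, and they are the leaves of a foliation without compact leaves. By Kneser's theorems~\cite[Chapter~I]{hh}, such a foliation is orientable and $M$ is a torus. So $X_j=a_jX$ with $X$ nowhere zero, and $P=X^*(\sum a_j^2)X$. Then $X$ is globally hypoelliptic. By the theorem of Greenfield and Wallach~\cite{gw73}, it is smoothly conjugate to a constant field with irrational, non-Liouville slope. Conversely, such a field $X$ is globally hypoelliptic~\cite{gw72}, and then so is $P=-\rho^{-1}X\,\rho(\sum a_j^2)X$. \qed

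\section{Example: global hypoellipticity without exact regularity}\label{sec:exa}

\begin{Thm}\label{thm:exa}
There is a transitive system on a compact four-dimensional manifold, with $P$ elliptic on a dense open set, such that $Q=P+1$ has loss $\epsilon$ for every $\epsilon>0$ but is not exactly regular.
\end{Thm}

\subsection*{The operator}

Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with larger eigenvalue $\lambda>2$, and let $\TT=\R/\Z$. Let $M$ be the quotient of $\R\times\TT\times\TT^2$ by $(x_1+1,x_2,y)\sim(x_1,x_2,A^{-1}y)$, with density $dx\,dy$. For $0\le x_1\le1$ the fields are
\[
\del_{x_1}+a(x)\cdot\del_y,\qquad\del_{x_2},\qquad\psi(x)\del_{y_1},\qquad\psi(x)\del_{y_2}.
\]
Here $a$ (with values in $\R^2$) and $\psi\ge0$ are smooth and flat at $x_1=0,1$, and we extend them periodically. The set $\{\psi>0\}$ is a union of small discs centered at the points of a dense sequence. So the system is transitive and $P$ is generically elliptic.

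The Fourier coefficients in $y$ of a function on $M$ satisfy $u_k(x_1+1,x_2)=u_{Ak}(x)$. On $u_k$, viewed as a function on $\R\times\TT$, the operator $Q$ acts in the strip $\nu\le x_1\le\nu+1$ as
\[
Q_k=1-(\del_{x_1}+2\pi i\,A^\nu k\cdot a)^2-\del_{x_2}^2+4\pi^2|A^\nu k|^2\psi^2 .
\]

For each integer $g\ge1$, tile the band $B_g=\{2^{-g-2}\le x_1-\frac14\le2^{-g-1}\}$ by squares of side $d=2^{-g-2}/g$. They form $g$ columns and $1/d$ rows. We set $a=\beta_g(x_1)\Phi_g(x_2)$ on $B_g$, and $a=0$ off the bands, where:
\begin{itemize}
\item in each column, $\beta_g$ is a bump of integral one, supported on the central interval of length $\delta$;
\item each row is divided into $2m$ equal intervals, on which $\Phi_g$ takes constant values $\Phi^1,\dots,\Phi^{2m}\in\R^2$ (depending on the row), except within $\delta\le d/(8m)$ of the endpoints, where it interpolates them by a fixed partition of unity.
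\end{itemize}
We shall choose first all the $m=m_g$, then all the $\delta=\delta_g$ and the discs, and finally the values. The latter will be small enough for $a$ to be smooth.

\subsection*{The loss is arbitrarily small}

Fix $g$. Call $k\in\Z^2$ \emph{good} if in every row
\[
\sum_{i=1}^m\cos\big(2\pi k\cdot(\Phi^{2i}-\Phi^{2i-1})\big)\le m/2 .
\]
Let $L=\lfloor g^{-1/2}\log|k|\rfloor$. We claim that for large $m$ and almost every choice of the values, all but finitely many $k$ have the following property:
\begin{equation}\label{eq:good}
\text{at least half of the $A^\nu k$ with $1\le\nu\le L$ are good, and likewise for $-L\le\nu\le-1$.}
\end{equation}
Take the values independent and uniform modulo $\Z^2$. Since $\lambda>2$, for $k\neq0$ no nontrivial sum $\sum\pm A^\nu k$ over distinct $\nu$ vanishes. Together with $e^{\tau\cos\theta}\le\cosh\tau+\sinh\tau\cos\theta$, this shows that a sum of $m|I|$ of our cosines, over $i\le m$ and $\nu$ in a finite set $I$, has exponential moment at most $e^{\tau^2m|I|/2}$. So a given row fails for all $\nu\in I$ with probability at most $e^{-m|I|/8}$. Hence~\eqref{eq:good} fails with probability at most $2d^{-1}2^Le^{-mLd/16}$. This is summable in $k$ for large $m$, which proves the claim.

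If $k$ is good, then on each square $\square$ of $B_g$, with $C$ absolute,
\begin{equation}\label{eq:cell}
\int_\square|v|^2\le Cd^2\mathcal E,\qquad\mathcal E=\int_\square|(\del_{x_1}+2\pi ik\cdot a)v|^2+|\del_{x_2}v|^2 .
\end{equation}
Indeed, let $c_\pm$ be the means of $v$ on the two rectangles on either side of $\supp\beta_g$, and let $v_\pm$ be the traces of $v$ on their inner sides. Then $\|v_\pm-c_\pm\|_{L^2}^2\le Cd\,\mathcal E$. Integrating across $\supp\beta_g$ gives $\|v_+-e^{-2\pi ik\cdot\Phi_g}v_-\|_{L^2}^2\le\delta\mathcal E$. Goodness gives $\|c_+-e^{-2\pi ik\cdot\Phi_g}c_-\|^2_{L^2}\ge cd|c_-|^2$. So $|c_\pm|^2\le C\mathcal E$, and~\eqref{eq:cell} follows from Poincar\'e's inequality and one more integration across $\supp\beta_g$.

Now let $k$ satisfy~\eqref{eq:good}. Choose a Lipschitz function $w(x_1)$ that vanishes outside $[-L,L+1]$ and is at least $cgL/2$ on $[0,1]$. We can take $|w'|\le c/d$ on the translates of $B_g$ in the strips with $A^\nu k$ good, and $w'=0$ elsewhere. For a small absolute $c$, \eqref{eq:cell} gives $\re\langle Q_kv,e^{2w}v\rangle\ge\|e^wv\|^2$. Splitting $f_k$ at the ends of $[-L,L+1]$, we obtain, with norms in $L^2([0,1]\times\TT)$,
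\[
\|(Q^{-1}f)_k\|\le\sum_{|\nu|\le L}\|f_{A^\nu k}\|+C_g|k|^{-c\sqrt g/2}\|f\|_{L^2(M)} .
\]
In the sum, $|A^\nu k|\ge|k|^{1-g^{-1/2}\log\lambda}$. Given $s\ge0$ and $\epsilon>0$, take $g$ large. It follows that for $f\in H^{s+\epsilon}$ the function $Q^{-1}f$ has $s$ derivatives in $L^2$ in the $y$ variables. On $\Sigma$ the variables dual to $y$ do not all vanish, and off $\Sigma$ the operator is elliptic. Hence $Q^{-1}f\in H^s$. By the closed graph theorem and duality, $Q^{-1}$ is bounded from $H^{s+\epsilon}$ to $H^s$ for all real $s$. So $Q$ has loss $\epsilon$.

\subsection*{Exact regularity fails}

Let $f\ge0$ be smooth, supported in $\{\frac12<x_1<1\}$, and at least $1$ on $U=\{\frac58\le x_1\le\frac78\}$. For $\nu\ge1$ let $f^\nu(x)=f(x_1-\nu,x_2)$. Let $x_t$ be Brownian motion on $\R\times\TT$, with generator $\del_{x_1}^2+\del_{x_2}^2$, and let $\pi_\nu$ be the finite measure $e^{-t}f^\nu(x_0)f(x_t)\,dt\,dx_0\,d\PP$. For $k=(l,0)$, the Feynman--Kac formula gives
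\[
I_\nu(l):=\langle Q_k^{-1}f,f^\nu\rangle=\int e^{2\pi il\Theta-l^2Y}\,d\pi_\nu .
\]
Here $Y\ge0$ vanishes on paths that avoid $\{\psi>0\}$. Also $\Theta=\sum_g\Theta_g$, where $\Theta_g$ is the integral along the path of the form equal to $A^j(1,0)\cdot\Phi_g\,\beta_g\,dx_1$ in the $j$-th strip.

Let $E$ be the periodic set made of $\{\psi>0\}$ and all the sets $\supp\beta_g\times\supp\Phi_g'$, and let $\Omega'$ be the event that the path avoids $E$. Points are polar for planar Brownian motion. So, given $\epsilon_0>0$, we can take the discs and the $\delta_g$ so small that, off a subset $U'\subset U$ of measure at most $\epsilon_0$, a path starting in $U$ meets $E$ before time $2$ with probability at most $\epsilon_0$. Fix $\epsilon_0$ small. Then from any translate of $U\setminus U'$, the path is in the preceding translate at any given time in $[1,2]$, without having met $E$, with probability bounded below. Hence $\pi_\nu(\Omega')\ge p_0^\nu$ for some $p_0>0$.

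Each $\Theta_g$ is a linear combination of the coordinates of the values of $\Phi_g$. Its random coefficients do not depend on those values, and on $\Omega'$ they are integers. We now choose the values inductively, always in the set of full measure found above. Once those of $\Phi_1,\dots,\Phi_g$ are fixed, Dirichlet's theorem gives $l_g\ge1$ such that $l_g(\Theta_1+\dots+\Theta_g)$ is within $1/g$ of $\Z$ on $\Omega'$, off a set of measure $1/g$ for $\sum2^{-\nu}\pi_\nu$. We take the values of each later $\Phi_{g'}$ so small that $|l_g\Theta_{g'}|\le2^{-g'}$ off a set of measure $2^{-g'}$. Then $l_g\Theta\to0$ modulo $1$, in measure on $\Omega'$.

The sum $J^{-1}\sum_{|j|<J}(1-|j|/J)e^{2\pi ij\theta-j^2Y}$ is nonnegative, being a Fej\'er kernel convolved with a Gaussian. It equals $1$ when $\theta=Y=0$. Therefore
\[
\liminf_{g\to\infty}\frac1J\sum_{|j|<J}\Big(1-\frac{|j|}J\Big)I_\nu(jl_g)\ge\pi_\nu(\Omega')\ge p_0^\nu .
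\]
If $Q^{-1}$ is bounded on $H^s$, with $s>0$, then $|I_\nu(l)|\le C|k|^s|A^\nu k|^{-s}\le C'\lambda^{-s\nu}$ for all $l\ne0$. Letting $J\to\infty$ we get $p_0^\nu\le C'\lambda^{-s\nu}$ for all $\nu$. This is false for large $s$, and Theorem~\ref{thm:exa} is proved. \qed

\section{Propagation of regularity}\label{sec:prop}

In this section we assume neither transitivity nor~\eqref{eq:F}.

\begin{Thm}\label{thm:prop}
Suppose that~\eqref{eq:C} holds, and let $U\subset M$ be an open set that meets every orbit. If $u\in\D'(M)$ is smooth in $U$ and $Pu\in\cinfty(M)$, then $u\in\cinfty(M)$.
\end{Thm}

\begin{proof}
By compactness there is $\psi\in\mathscr C_c^\infty(U)$, $\psi\ge0$, such that $\{\psi>0\}$ meets every orbit. Add to the system the fields $\psi Y_i$, where the $Y_i$ span $TM$. All orbits of the new system are open, so it is transitive. The new characteristic set is the part of $\Sigma$ over $\{\psi=0\}$. There the added fields vanish to second order, so their Hamiltonian lifts vanish, and~\eqref{eq:C} holds with the same functions $F$. The new operator $P'$ is therefore exactly regular by Theorem~\ref{thm:main}. Since $P'u$ is smooth, so is $u$.
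\end{proof}

\begin{Rem}
The operators on $T\times G$ studied in~\cite{afr1} are of the form~\eqref{eq:P}, because $\Delta_T$ is a sum of squares by Nash's embedding theorem. Their fields commute with $\Delta_G$, and the $G$-component $\zeta_G$ of a covector does not vanish on $\Sigma$. So~\eqref{eq:C} holds with $F=|\zeta_G|^{-s}$ near $\Sigma$. Theorem~\ref{thm:prop} then gives the propagation of smoothness from sets $U\times G$ obtained in~\cite[Theorem~7.1]{afr1}.
\end{Rem}

\end{document}
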